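\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[left=2cm,right=2cm,top=3.5cm,bottom=3.5cm]{geometry}
\usepackage{mdframed}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}

\newcommand{\vu}{\mathbf{u}}
\newcommand{\vB}{\mathbf{B}}
\newcommand{\vV}{\mathbf{V}}
\newcommand{\vU}{\mathbf{U}}
\newcommand{\vJ}{\mathbf{J}}
\newcommand{\vN}{\mathbf{N}}
\newcommand{\vw}{\mathbf{w}}
\newcommand{\vg}{\mathbf{g}}
\newcommand{\vn}{\mathbf{n}}
\newcommand{\vom}{\boldsymbol{\omega}}
\newcommand{\vt}{\vartheta}
\newcommand{\Div}{{\rm div}_x}
\newcommand{\Grad}{\nabla_x}
\newcommand{\Del}{\Delta_x}
\newcommand{\Curl}{{\bf curl}_x}
\newcommand{\Du}{\mathbb{D}\vu}
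\newcommand{\PP}{\mathbb{P}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\Dt}{\frac{\rm d}{{\rm d}t}}
\newcommand{\dt}{\,{\rm d}t}
\newcommand{\intO}[1]{\int_\Omega #1 \,{\rm d}x}
\newcommand{\intB}[1]{\int_{\partial\Omega} #1 \,{\rm d}S}
\newcommand{\ue}{\underline{e}}

\begin{document}

\title{Global regularity of three--dimensional magnetoconvection\\ with viscous and Ohmic heating}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the heat released by friction rules out singularities in a three--dimensional incompressible Newtonian fluid. The thermal diffusivity is constant, and the viscosity grows like a power $\alpha \in [\frac13,\frac12]$ of the internal energy, as in the hard sphere and Sutherland laws. The fluid may carry a magnetic field whose diffusivity obeys a law of the same type, and it may be driven by buoyancy and by heat exchange through the boundary. Regular data of any size give rise to a unique global classical solution. Any finite energy data give rise to a global solution that is classical for all positive times.
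\end{abstract}

\tableofcontents

\section{Introduction}
\label{i}

Convection in a star is maintained by the energy crossing its boundary, and the resulting flow is far from equilibrium. Feireisl, Gwiazda, Kwon, and \'Swierczewska-Gwiazda \cite{FGKS}, building on Ducomet and Feireisl \cite{DF}, developed a theory of \emph{weak} solutions for this regime. They consider a compressible conducting fluid whose viscosity and magnetic diffusivity increase with the temperature. Weak solutions are used because no mechanism is known that would keep large classical solutions regular. For compressible fluids with constant viscosity, singularities do occur, see Merle et al.\ \cite{MRRS} and, with heat conduction, Gu and Huang \cite{GH}.

The temperature dependence of the transport coefficients offers such a mechanism. A concentrating flow heats the fluid, the heat raises the viscosity, and the viscosity opposes further concentration. We prove that this feedback excludes singularities in three space dimensions when the fluid is incompressible. The fluid fills the horizontally periodic layer $\Omega = \TT^2 \times (0,1)$. Its velocity $\vu$, magnetic field $\vB$, and temperature $\vt$ obey the following equations.

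\begin{mdframed}
\noindent{\bf Incompressibility}
\begin{equation} \label{p1}
\Div \vu = 0 .
\end{equation}
{\bf Momentum equation}
\begin{equation} \label{p2}
\partial_t \vu + \vu\cdot\Grad \vu + \Grad \Pi = \Div \big( 2\mu(\vt) \Du \big) + \vB\cdot\Grad\vB + b(\vt)\vg .
\end{equation}
{\bf Induction equation}
\begin{equation} \label{p3}
\partial_t \vB + \Curl(\vB\times\vu) + \Curl\big(\zeta(\vt)\Curl\vB\big) = 0, \qquad \Div\vB = 0 .
\end{equation}
{\bf Internal energy balance}
\begin{equation} \label{p4}
\partial_t e(\vt) + \vu\cdot\Grad e(\vt) - \Div\big(\kappa(\vt)\Grad\vt\big) = 2\mu(\vt)|\Du|^2 + \zeta(\vt)|\Curl\vB|^2 .
\end{equation}
\end{mdframed}

Here $\Du = \frac12(\Grad\vu + \Grad^t\vu)$, $\Pi$ is the total pressure, and $b(\vt)\vg$ is the buoyancy force. For $\vB \equiv 0$ we get the incompressible \emph{Navier--Stokes--Fourier system}.

As in \cite{FGKS}, the walls are impermeable and free of tangential stress,
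\begin{equation} \label{p5}
\vu\cdot\vn|_{\partial\Omega} = 0, \qquad (\Du\,\vn)\times\vn|_{\partial\Omega} = 0,
\end{equation}
and the magnetic field satisfies
\begin{equation} \label{p6}
\mbox{either}\quad \vB\times\vn|_{\partial\Omega} = 0, \qquad \mbox{or}\quad \vB\cdot\vn|_{\partial\Omega} = 0,\ \ \Curl\vB\times\vn|_{\partial\Omega} = 0 .
\end{equation}
These conditions allow a uniform background field of any strength, vertical in the first case and horizontal in the second. The fluid exchanges heat with surroundings kept at a temperature $\vt_B$,
\begin{equation} \label{p7}
-\kappa(\vt)\Grad\vt\cdot\vn = \lambda\big(e(\vt) - e(\vt_B)\big) \ \mbox{ on } \partial\Omega, \qquad \lambda \geq 0 .
\end{equation}

We assume that the thermal diffusivity $\kappa/e'$ is constant, and that $\mu$ and $\zeta$ grow like $e^\alpha$ with $\frac13\le\alpha\le\frac12$. The basic example is
\begin{equation} \label{p8}
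e = c_v\vt, \qquad \kappa = {\rm const}, \qquad \mu = \mu_0 + \mu_1\sqrt{\vt}, \qquad \zeta = \zeta_0 + \zeta_1\sqrt{\vt},
\end{equation}
where $\mu_0,\zeta_0\ge0$, and $\mu_1,\zeta_1>0$ may be arbitrarily small. We obtain two results.
\begin{itemize}
\item Regular initial data of any size give rise to a unique classical solution defined for all times (Theorem \ref{T1}).
\item Any finite energy data, with temperature bounded below, give rise to a global solution that is classical for $t>0$ (Theorem \ref{T2}).
\end{itemize}
No smallness, symmetry, or restriction on the Prandtl number is imposed. To our knowledge, no large data regularity theorem was available in three dimensions, even for $\vB\equiv0$. The compressible system of \cite{FGKS} is not covered, see Section \ref{C}.

The hope that heating regularizes the flow is an old one. Ladyzhenskaya \cite{La} proposed stresses growing superlinearly in $\Du$, motivated in part by the kinetic theory of gases; see M\'alek et al.\ \cite{MNRR} for the theory of these models. For the Newtonian system with temperature dependent coefficients, global weak solutions were constructed by Feireisl and M\'alek \cite{FM} and by Bul\'{\i}\v{c}ek, Feireisl, and M\'alek \cite{BFM}. Bul\'{\i}\v{c}ek, Lewandowski, and M\'alek \cite{BLM} allowed polynomially growing coefficients and formulated a regularity conjecture based on scaling. In their conjecture the thermal diffusivity grows as well, so it is related to our result but is not settled by it. The closest work in method is that of Giovangigli \cite{Gi}. He studied temperature weighted gradient functionals, called higher order entropies, and proved dissipation inequalities for them under a smallness condition on the solution.

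The proof rests on two observations. We explain them for $\vB=0$, $e=\vt$, and $\mu=\sqrt\vt$. In terms of $\sigma=\sqrt\vt$, the viscous force in the equation for $\vu$ and the source in the equation for $\sigma$ are
\[
\Div(2\sigma\Du) = -\frac{\delta}{\delta\vu}\intO{\sigma|\Du|^2}, \qquad |\Du|^2 = \frac{\delta}{\delta\sigma}\intO{\sigma|\Du|^2}.
\]
The functional is convex in $\vu$ and linear in $\sigma$. Hence viscosity and heating together form a \emph{monotone} operator, of the saddle type considered by Rockafellar \cite{Ro}. Heat conduction is monotone in $\sigma$ as well, because the heat flow contracts the Hellinger distance, see e.g.\ Luise and Savar\'e \cite{LS}. The equations can therefore be differentiated once, in space or in time, with no loss caused by the variable viscosity. The square root variable was used for local well posedness of a turbulence model by Fanelli and Granero-Belinch\'on \cite{FG}.

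The second observation concerns the vorticity $\vom=\Curl\vu$. Heating decreases the weight $1/\sigma$, so the balance of $\intO{|\vom|^2/\sigma}$ contains the damping term
\[
\intO{\frac{|\Du|^2|\vom|^2}{\sigma^2}} .
\]
This term is quartic in the velocity gradient, and together with the energy bounds it controls the cubic vortex stretching.

The hypotheses and the local theory are given in Section \ref{s}. Section \ref{m} is devoted to monotonicity. Global regularity is proved in Section \ref{g}, and finite energy data are treated in Section \ref{f}. Section \ref{C} discusses the scope of the results.

\section{Strong formulation}
\label{s}

We fix a lower bound $\underline\vt>0$ for the initial and boundary temperatures. All constitutive functions are assumed smooth on $[\underline\vt,\infty)$.

\subsection{Equation of state}

We suppose
\begin{equation} \label{c1}
\ue := e(\underline\vt)>0, \qquad e'>0, \qquad \lim_{\vt\to\infty} e(\vt)=\infty .
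\end{equation}
From now on $e\in[\ue,\infty)$ replaces $\vt$ as the unknown, and $\mu,\zeta,b$ are regarded as functions of $e$. The buoyancy satisfies
\begin{equation} \label{c2}
|b'(e)|\le C e^{-1/2}, \qquad \vg\in C^\infty(\overline\Omega;\mathbb{R}^3).
\end{equation}

\subsection{Transport coefficients}

The thermal diffusivity is a constant $\chi>0$, meaning
\begin{equation} \label{c3}
\kappa(\vt)\Grad\vt=\chi\Grad e .
\end{equation}
We write $\nu_1=\mu$ and $\nu_2=\zeta$. We suppose that there is $\underline\nu>0$ such that one of the following alternatives holds for $i=1,2$ and all $e\ge\ue$:
\begin{align}
\nu_i(e)&\ge\underline\nu\, e^{1/2}, & 0&\le e\nu_i'(e)\le\tfrac12\nu_i(e); \tag{A} \label{A}\\
\nu_i(e)&\ge\underline\nu\, e^{1/3}, & 0&\le e\nu_i'(e)\le\Lambda\nu_i(e)\ \mbox{ for some } \Lambda<\tfrac12 . \tag{B} \label{B}
\end{align}

\begin{Remark}
The hypotheses cover the following laws.
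\begin{itemize}
\item Constant $c_v$ and $\kappa$, with $\mu$ and $\zeta$ of the form $c_0+c_1\vt^\alpha$, where $c_0\ge0$, $c_1>0$, and $\frac13\le\alpha\le\frac12$. This includes \eqref{p8}. An admissible buoyancy is $b=\overline\vt/\vt-1$ with constant $\overline\vt$.
\item Constant $c_v$ and $\kappa$, with $\mu$ and $\zeta$ proportional to Sutherland's function $\vt^{3/2}/(\vt+S)$, provided $\underline\vt>2S$. Indeed, the energy is defined up to a constant, and the choice $e=c_v(\vt-2S)$ gives
\[
\frac{e\mu'(e)}{\mu(e)}=\frac{(\vt-2S)(\vt+3S)}{2\vt(\vt+S)}\le\frac12 .
\]
\item The radiative regime $e=a\vt^4$, $\kappa=4a\chi\vt^3$, $b=\vt$, with $\mu$ and $\zeta$ of the form $c_0+c_1\vt^\alpha$, $\frac43\le\alpha\le2$. Here \eqref{p7} is the Stefan--Boltzmann law.
\end{itemize}
\end{Remark}

\subsection{Boundary data}
\label{bd}

We suppose that $e_B=e(\vt_B)\in C^\infty(\partial\Omega)$ is independent of time and that $e_B\ge\ue$. Let the subscript $h$ denote horizontal components. Since the walls are flat and the fields are solenoidal, the boundary conditions read
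\begin{equation} \label{bc}
\begin{gathered}
u_3=0,\quad \partial_3\vu_h=0, \qquad \chi\partial_n e+\lambda e=\lambda e_B,\\
\mbox{and either}\quad \vB_h=0,\ \partial_3B_3=0 \quad\mbox{or}\quad B_3=0,\ \partial_3\vB_h=0 .
\end{gathered}
\end{equation}

We extend all fields by reflection to the torus $\TT=\TT^2\times(\mathbb{R}/2\mathbb{Z})$. The components that vanish in \eqref{bc} are odd in $x_3$. The other components, as well as $e$ and $\Pi$, are even, and $\vg$ is extended in the same way as $\vu$. If $(\vu,\vB,e)\in W^{2,p}(\Omega)$ satisfies \eqref{bc}, then $\vu,\vB\in W^{2,p}(\TT)$ and $e\in W^{1,p}(\TT)$. Moreover, equations \eqref{p1}--\eqref{p3} extend to $\TT$. Integration by parts in these equations thus produces no boundary terms. The balance \eqref{p4} is always considered in $\Omega$.

We write $\|\cdot\|_p$ for the norm in $L^p(\Omega)$ and $\langle\cdot,\cdot\rangle$ for the scalar product in $L^2(\Omega)$. The Helmholtz projection $\PP$ on $\TT$ commutes with derivatives and is bounded in $L^p$ for $1<p<\infty$. On reflected velocity fields it acts as the Helmholtz projection of $\Omega$. For solenoidal fields on $\TT$ we have
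\begin{equation} \label{korn}
\|\Grad\vu\|_p\le C_p\|\Du\|_p, \qquad \|\Grad\vB\|_p\le C_p\|\Curl\vB\|_p, \qquad 1<p<\infty .
\end{equation}

\subsection{Strong solutions}

We use the maximal regularity space
\[
X(t_1,t_2)=W^{1,6}(t_1,t_2;L^6(\Omega))\cap L^6(t_1,t_2;W^{2,6}(\Omega)).
\]
It embeds into $C([t_1,t_2];W^{5/3,6}(\Omega))$, and compactly into $C([t_1,t_2];C^1(\overline\Omega))$.

\begin{mdframed}
\begin{Definition}[{\bf Strong and classical solutions}]
A triple $(\vu,\vB,e)\in X(t_1,t_2)$ with $e\ge\ue$ is a \emph{strong solution} on $[t_1,t_2]$ if it satisfies \eqref{bc} and if \eqref{p1}--\eqref{p4} hold a.e.\ for some $\Pi$ with $\Grad\Pi\in L^6$. It is \emph{classical} on a time interval if, in addition, its first time derivatives and second space derivatives are continuous up to $\partial\Omega$ on that interval.

Initial data $(\vu_0,\vB_0,e_0)$ are \emph{regular} if they belong to $W^{5/3,6}(\Omega)$, satisfy \eqref{bc}, and $\Div\vu_0=\Div\vB_0=0$, $e_0\ge\ue$.
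\end{Definition}
\end{mdframed}

We recall the linear theory, see \cite[Chapter IV, Section 9]{LSU} and Denk, Hieber, and Pr\"uss \cite{DHP}. Let $\nu$ be positive and continuous on $[t_1,t_2]\times\overline\Omega$. Consider the scalar equation $\partial_ty-\nu\Del y=r\in L^6$. Impose a Dirichlet, Neumann, or Robin condition with smooth boundary data, and a compatible initial value in $W^{5/3,6}$. This problem has a unique solution in $X(t_1,t_2)$, bounded by the norms of the data. For zero initial value, the constant in the bound depends only on an upper bound for $t_2-t_1$, and on the upper bound, lower bound, and modulus of continuity of $\nu$.

\begin{Proposition}[{\bf Local theory}] \label{P1}
For regular initial data there exist $T_{\max}\in(0,\infty]$ and a unique maximal solution, which is strong on $[0,T]$ for every $T<T_{\max}$. If $T_{\max}<\infty$, then the solution does not belong to $X(\tau,T_{\max})$ for any $\tau<T_{\max}$.

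Every strong solution on $[t_1,t_2]$ is classical on $(t_1,t_2)$, and its time derivative belongs to $X$ on compact subintervals of $(t_1,t_2)$.
\end{Proposition}

\begin{proof}
For solenoidal $\vu$ we have $\Div(2\mu\Du)=-\Curl(\mu\,\Curl\vu)+2\sum_j\partial_j\mu\,\Grad u_j$. The field equations therefore take the diagonal form
\begin{equation} \label{diag}
\begin{aligned}
\partial_t\vu-\mu\Del\vu&=-\Grad\mu\times\Curl\vu+\PP\Big[2\sum_j\partial_j\mu\,\Grad u_j-\vu\cdot\Grad\vu+\vB\cdot\Grad\vB+b\vg\Big],\\
\partial_t\vB-\zeta\Del\vB&=-\Grad\zeta\times\Curl\vB+\Curl(\vu\times\vB),\\
\partial_te-\chi\Del e&=2\mu|\Du|^2+\zeta|\Curl\vB|^2-\vu\cdot\Grad e .
\end{aligned}
\end{equation}
Conversely, let \eqref{diag} and \eqref{bc} hold with solenoidal initial data. Then $d_1=\Div\vu$ and $d_2=\Div\vB$ solve $\partial_td_i=\Div(\nu_i\Grad d_i)$ on $\TT$, so they vanish.

Extend $\mu,\zeta,b$ smoothly below $\ue$, keeping $\mu$ and $\zeta$ positive. The right--hand side of \eqref{diag} is a map from $C^1(\overline\Omega)$ to $L^6(\Omega)$ that is Lipschitz on bounded sets. The linear theory and the contraction principle yield a unique local solution in $X$. Testing the last equation by $\min\{e-\ue,0\}$ gives $e\ge\ue$. A solution in $X(\tau,T_{\max})$ has regular data at a finite $T_{\max}$, so it can be continued.

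Now let $y=(\vu,\vB,e)$ be a strong solution and let $\psi(t)$ be a cut--off function supported in $(t_1,t_2)$. The function $Y=\psi(t)[y(t+h)-y(t)]/h$ solves the linear problem with zero initial and boundary data. The $L^6(\Omega)$ norm of its right--hand side is at most
\[
C\big(1+\|y(t+h)\|_{W^{2,6}}\big)\|Y(t)\|_{C^1}+|\psi'(t)|\,\big\|[y(t+h)-y(t)]/h\big\|_6 .
\]
Gronwall's lemma applied to $t\mapsto\|Y\|_{X(t_1,t)}^6$ bounds $Y$ in $X$ uniformly in $h$. Hence $\psi\partial_ty\in X$.

It follows that $\partial_ty$ and the right--hand side of \eqref{diag} are H\"older continuous in $\overline\Omega$, locally uniformly in time. Here we use that the Helmholtz projection of $\Omega$ is bounded in H\"older spaces. Elliptic Schauder estimates then show that $y$ is classical.
\end{proof}

\section{Monotonicity}
\label{m}

In this section and the next we fix $T>0$. We consider the solution of Proposition \ref{P1} on an interval $[0,T')$ with $T'\le\min\{T,T_{\max}\}$, and we suppose
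\begin{equation} \label{E0}
\intO{\Big(\frac12|\vu_0|^2+\frac12|\vB_0|^2+e_0\Big)}\le E_0 .
\end{equation}
The constants $c,C>0$, and those implicit in the symbol $\lesssim$, depend only on $T$, $E_0$, and the functions and parameters fixed in Section \ref{s}. The symbol $\delta$ denotes an arbitrarily small positive number.

\subsection{Change of variables}

We put
\[
\sigma=\sqrt{e-\ue/2}, \qquad G=\frac{|\Grad\sigma|^2}{\sigma}, \qquad \vV=(\vu,\vB), \qquad \vU=(\vV,\sigma).
\]
Thus $\sigma\gtrsim1$ and $e/2\le\sigma^2\le e$. Next, we denote
\[
\vom=\Curl\vu,\qquad \vJ=\Curl\vB, \qquad W=(W_1,W_2)=\cL\vV=(\sqrt2\,\Du,\vJ),
\]
\[
\nu W=(\nu_1W_1,\nu_2W_2), \qquad f=\nu W\cdot W=2\mu|\Du|^2+\zeta|\vJ|^2 .
\]
Let $\cL^*$ be the formal adjoint of $\cL$. The system becomes
\begin{equation} \label{sys}
\partial_t\vU+\cA(\vU)+(\Grad\Pi,0,0)=\mathcal{N}:=\big(\vN+(b\vg,0),\,-\vu\cdot\Grad\sigma\big),
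\end{equation}
where
\[
\cA(\vU)=\Big(\cL^*(\nu W),\ -\chi(\Del\sigma+G)-\frac{f}{2\sigma}\Big),\qquad
\vN=(\vB\cdot\Grad\vB-\vu\cdot\Grad\vu,\ \vB\cdot\Grad\vu-\vu\cdot\Grad\vB).
\]
With $\sigma_B=\sqrt{e_B-\ue/2}$, the thermal boundary condition reads
\begin{equation} \label{Gam}
\partial_n\sigma=\Gamma(x,\sigma):=\frac{\lambda}{2\chi}\Big(\frac{\sigma_B^2}{\sigma}-\sigma\Big).
\end{equation}
Note that $|\Gamma|\lesssim\sigma$, $|\nabla_h\Gamma|+|\partial_\sigma\Gamma|\lesssim1$, and $\partial_\sigma\Gamma\le0$.

In both cases \eqref{A} and \eqref{B} we have
\begin{equation} \label{nu}
1\lesssim\nu_i\lesssim\sigma, \qquad 0\le\partial_\sigma\nu_i\le\frac{\nu_i}{\sigma}\lesssim1, \qquad |b|\lesssim\sigma, \qquad |\partial_\sigma b|\lesssim1 .
\end{equation}
The numbers
\[
k_i=1-\frac{\sigma\partial_\sigma\nu_i}{\nu_i}=1-\frac{2\sigma^2\nu_i'(e)}{\nu_i(e)}\in[0,1]
\]
satisfy
\begin{equation} \label{k}
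k_i\ge\frac{\ue}{2e}\gtrsim\sigma^{-2}\ \mbox{ under \eqref{A}}, \qquad k_i\ge1-2\Lambda>0\ \mbox{ under \eqref{B}}.
\end{equation}
The first of these bounds is the reason for subtracting $\ue/2$ in the definition of $\sigma$.

\subsection{Energy bounds}

The basic quantities are
\begin{gather*}
\cH=1+\intO{f}, \qquad \cE=1+\|\Grad\vU\|_2^2,\\
\cD=\sum_{i=1}^2\intO{\nu_i\Big(|\Grad W_i|^2+k_i\frac{|W_i|^2|\Grad\sigma|^2}{\sigma^2}\Big)}+\intO{\big(|\Grad^2\sigma|^2+G^2\big)} .
\end{gather*}
The field equations imply
\begin{equation} \label{en}
\frac12\Dt\|\vV\|_2^2+\intO{f}=\intO{b\vg\cdot\vu}, \qquad \Dt\intO{e}=\intO{f}+\lambda\intB{(e_B-e)} .
\end{equation}
Since $|b|\lesssim\sqrt e$, Gronwall's lemma gives
\begin{equation} \label{en1}
\sup_{t<T'}\|\vU(t)\|_2+\int_0^{T'}\cH\dt\lesssim1 .
\end{equation}
By \eqref{korn}, \eqref{en1}, and the Poincar\'e and Sobolev inequalities on $\TT$,
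\begin{equation} \label{basic}
\|\vV\|_{W^{1,2}}^2\lesssim\min\{\cH,\cE\}, \qquad \|\sigma\|_{W^{1,2}}^2\lesssim\cE, \qquad \|\Grad\vV\|_{W^{1,2}}^2\lesssim\cD, \qquad \|\vV\|_4^4\lesssim\cH\cE .
\end{equation}
Moreover, $\|\Grad\vV\|_2^2\le\|\vV\|_2\|\Del\vV\|_2$ and $\|\Grad\sigma\|_2^2\le\|\sigma\|_2\|G\|_2$. Therefore
\begin{equation} \label{super}
\cE^2\lesssim1+\cD .
\end{equation}

\subsection{Dissipative terms}

The following pointwise inequality is the infinitesimal form of the monotonicity described in Section \ref{i}.

\begin{Lemma} \label{L1}
Let $\partial$ be a first order derivative in space or in time. Then
\[
\partial(\nu W)\cdot\partial W-\partial\Big(\frac{f}{2\sigma}\Big)\partial\sigma\ \ge\ \sum_{i=1}^2\nu_i\Big(\frac14|\partial W_i|^2+\frac{k_i}{6}\frac{|W_i|^2|\partial\sigma|^2}{\sigma^2}\Big).
\]
\end{Lemma}

\begin{proof}
Put $Y=\partial W_i$ and $Z=W_i\,\partial\sigma/\sigma$. Then
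\[
\partial(\nu_iW_i)\cdot\partial W_i=\nu_i\big(|Y|^2+(1-k_i)Y\cdot Z\big), \qquad
\partial\Big(\frac{\nu_i|W_i|^2}{2\sigma}\Big)\partial\sigma=\nu_i\Big(Y\cdot Z-\frac{k_i}{2}|Z|^2\Big).
\]
The difference equals $\nu_i\big(|Y|^2-k_iY\cdot Z+\frac{k_i}{2}|Z|^2\big)$. Since $0\le k_i\le1$, we have $k_i|Y||Z|\le\frac34|Y|^2+\frac{k_i}{3}|Z|^2$, and the claim follows.
\end{proof}

\begin{Lemma} \label{L2}
For each $t\in(0,T')$,
\[
\langle\cA(\vU),-\Del\vU\rangle\ge c\,\cD-C\cH\cE .
\]
\end{Lemma}

\begin{proof}
We integrate by parts on $\TT$ in the part involving $\vV$, and in $\Omega$ in the heating term. This gives
\begin{align}
\langle\cA(\vU),-\Del\vU\rangle&=\sum_{j=1}^3\intO{\Big[\partial_j(\nu W)\cdot\partial_jW-\partial_j\Big(\frac{f}{2\sigma}\Big)\partial_j\sigma\Big]} \nonumber\\
&\quad+\chi\intO{(\Del\sigma+G)\Del\sigma}+\intB{\frac{f}{2\sigma}\Gamma}. \label{m1}
\end{align}
By Lemma \ref{L1}, the first line dominates the part of $\cD$ that involves $W$. We now treat the two remaining terms.

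\medskip\noindent{\bf Heat conduction.}
We use the classical computation of the dissipation of Fisher information. Let $\mathbb{M}=\Grad^2\sigma-\Grad\sigma\otimes\Grad\sigma/\sigma$. Then
\begin{align*}
\Div(G\Grad\sigma)&=G\Del\sigma+\frac2\sigma\Grad^2\sigma\,\Grad\sigma\cdot\Grad\sigma-G^2\\
&=2G^2+G\,{\rm tr}\,\mathbb{M}+\frac2\sigma\mathbb{M}\Grad\sigma\cdot\Grad\sigma .
\end{align*}
As the boundary is flat, we also have
\[
\intO{\big(|\Del\sigma|^2-|\Grad^2\sigma|^2\big)}=-2\intB{\nabla_h\sigma\cdot\nabla_h\partial_n\sigma}.
\]
Combining this with the first expression for $\Div(G\Grad\sigma)$, we obtain
\[
\intO{(\Del\sigma+G)\Del\sigma}=\intO{|\mathbb{M}|^2}+\intB{\big(G\Gamma-2\nabla_h\sigma\cdot\nabla_h\partial_n\sigma\big)} .
\]
The second expression and Young's inequality yield
\[
\intO{\big(G^2+|\Grad^2\sigma|^2\big)}\lesssim\intO{|\mathbb{M}|^2}+\intB{G|\Gamma|}.
\]
By \eqref{Gam} and the trace inequality, all these boundary integrals are bounded by
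\[
C\intB{\big(1+|\Grad\sigma|^2\big)}\le\delta\|\Grad^2\sigma\|_2^2+C_\delta\cE .
\]
Consequently,
\[
\intO{(\Del\sigma+G)\Del\sigma}\ge c\intO{\big(|\Grad^2\sigma|^2+G^2\big)}-C\cE .
\]

\noindent{\bf Heating at the wall.}
Since $|\Gamma|\lesssim\sigma$, it remains to estimate $\intB{f}$. Fix $i$, let $w=|W_i|$, and for $s>0$ set
\[
\Psi=\min\big\{\nu_iw^2,\ s\nu_i^{3/2}w\big\}.
\]
We distinguish the regions $w\le s\sqrt{\nu_i}$ and $w>s\sqrt{\nu_i}$, and use $|\Grad\nu_i|\lesssim|\Grad\sigma|$. This gives
\[
\nu_iw^2\le\Psi+\frac{w^4}{s^2}, \qquad |\Grad\Psi|\lesssim\nu_iw|\Grad w|+s\sqrt{\nu_i}\,w|\Grad\sigma| .
\]
Apply the trace embedding $W^{1,1}(\Omega)\hookrightarrow L^1(\partial\Omega)$ to $\Psi$, and $W^{1,2}(\Omega)\hookrightarrow L^4(\partial\Omega)$ to $w$. We get
\[
\intB{f}\lesssim\cH+(\cH\cD)^{1/2}+s(\cH\cE)^{1/2}+s^{-2}\cD^2 .
\]
Optimizing in $s$ bounds the last two terms by $C(\cH\cE)^{1/3}\cD^{2/3}$. Thus $\intB{f}\le\delta\cD+C_\delta\cH\cE$. Inserting both estimates in \eqref{m1} proves the lemma.
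\end{proof}

\section{Global regularity}
\label{g}

\begin{mdframed}
\begin{Theorem}[{\bf Global classical solutions}] \label{T1}
Let \eqref{c1}--\eqref{c3} hold, together with \eqref{A} or \eqref{B}, and let the boundary data be as in Section \ref{bd}.

Then for any regular initial data, problem \eqref{p1}--\eqref{p7} has a unique solution that is strong on $[0,T]$ for every $T>0$. The solution is classical for $t>0$. Moreover, for $0<t\le T$ and $0<\tau<T$,
\begin{gather}
\|\Grad\vu(t)\|_2^2+\|\Grad\vB(t)\|_2^2+\|\Grad\sqrt{e}(t)\|_2^2\le\frac{C(T,E_0)}{t}, \label{g1}\\
\|(\vu,\vB,e)\|_{X(\tau,T)}\le C(\tau,T,E_0). \label{g2}
\end{gather}
The constants depend on the initial data only through the energy bound \eqref{E0}.
\end{Theorem}
\end{mdframed}

\begin{Remark}
By uniqueness, $\vB_0=0$ implies $\vB\equiv0$. The theorem therefore contains global regularity for the three--dimensional incompressible Navier--Stokes--Fourier system, in particular for $\mu=\mu_0+\mu_1\sqrt\vt$ with any $\mu_1>0$. The bounds degenerate as $\mu_1\to0$, so nothing follows for constant viscosity.
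\end{Remark}

We prove Theorem \ref{T1} in five steps. The first three establish \eqref{g1}. Because the viscosity depends on the solution, this bound does not yet give regularity. The last two steps use monotonicity a second time to obtain \eqref{g2}.

\subsection{Gradients}

We take the scalar product of \eqref{sys} with $-\Del\vU$. The pressure drops out. Define
\[
\Phi(x,\sigma)=-\int_{\sigma_B(x)}^\sigma\Gamma(x,z)\,{\rm d}z, \qquad\mbox{so that}\quad 0\le\Phi\lesssim\sigma^2 .
\]
Then \eqref{Gam} gives
\[
\langle\partial_t\vU,-\Del\vU\rangle=\Dt\Big(\frac12\|\Grad\vU\|_2^2+\intB{\Phi}\Big).
\]

Next, write $\Curl\vV=(\vom,\vJ)$. The components of $\Curl\vN+\vu\cdot\Grad\Curl\vV$ are
\[
\vom\cdot\Grad\vu+\vB\cdot\Grad\vJ-\vJ\cdot\Grad\vB \qquad\mbox{and}\qquad \vB\cdot\Grad\vom+O(|\Grad\vu||\Grad\vB|).
\]
Since $(\vom\cdot\Grad\vu)\cdot\vom=\Du\,\vom\cdot\vom$, we have
\begin{equation} \label{curlN}
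\big(\Curl\vN+\vu\cdot\Grad\Curl\vV\big)\cdot\Curl\vV=\vB\cdot\Grad(\vom\cdot\vJ)+R, \qquad |R|\lesssim|\Du||\vom|^2+|\Grad\vu||\Grad\vB|^2 .
\end{equation}
In particular, $\langle\vN,-\Del\vV\rangle=\intO{R}$.

The convective term in the equation for $\sigma$ contributes
\[
\intO{(\vu\cdot\Grad\sigma)\Del\sigma}=-\intO{\Du\,\Grad\sigma\cdot\Grad\sigma}+\intB{(\vu\cdot\Grad\sigma)\Gamma}.
\]
By \eqref{basic}, the boundary integral is bounded by
\[
C\|\vu\|_{L^4(\partial\Omega)}\|\sigma\|_{L^4(\partial\Omega)}\|\Grad\sigma\|_{L^2(\partial\Omega)}\lesssim(\cH\cE)^{1/2}(\cD+\cE)^{1/2}.
\]
The buoyancy contributes at most $C\|\sigma\|_2\|\Del\vu\|_2\lesssim\cD^{1/2}$. Together with Lemma \ref{L2}, these estimates give
\begin{equation} \label{step1}
\Dt\Big(\frac12\|\Grad\vU\|_2^2+\intB{\Phi}\Big)+c\,\cD\le C(\cT+\cH\cE),
\end{equation}
where $\cT$ collects the \emph{stretching terms},
\[
\cT=\intO{\big(|\Du||\vom|^2+|\Grad\vu||\Grad\vB|^2+|\Du||\Grad\sigma|^2\big)} .
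\]

\subsection{Heating}

We set
\[
\vw=(\vom,\vJ)\ \mbox{ under \eqref{A}}, \qquad \vw=W\ \mbox{ under \eqref{B}},
\]
and introduce the quartic quantity
\[
\cQ=\intO{\frac{f+|\Grad\sigma|^2}{\sigma^3}\,|\vw|^2} .
\]
In both cases $|\Grad\vw|\lesssim|\Grad W|$ pointwise, because
$\partial_j\partial_ku_i=\partial_j(\Du)_{ik}+\partial_k(\Du)_{ij}-\partial_i(\Du)_{jk}$.

\begin{Lemma} \label{L3}
For $t\in(0,T')$,
\[
\Dt\intO{\frac{|\vw|^2}{\sigma}}+c\,\cQ\le C(\cD+\cT+\cH\cE).
\]
\end{Lemma}

\begin{proof}
By \eqref{sys}, the weight $1/\sigma$ satisfies
\[
(\partial_t+\vu\cdot\Grad-\chi\Del)\frac1\sigma=-\frac{f}{2\sigma^3}-3\chi\frac{|\Grad\sigma|^2}{\sigma^3}.
\]
Multiply this equation by $|\vw|^2$ and integrate. For the diffusion term we have
\[
\intO{|\vw|^2\Del\frac1\sigma}\le\intO{\Big(\frac{|\Grad\sigma|^2|\vw|^2}{\sigma^3}+\frac{|\Grad\vw|^2}{\sigma}\Big)}+C\intB{|\vw|^2}.
\]
The last two terms are $\lesssim\cD$ by \eqref{basic}. We arrive at
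\[
\Dt\intO{\frac{|\vw|^2}{\sigma}}+c\,\cQ\le C\cD+2I, \qquad I=\intO{\frac{\vw}{\sigma}\cdot(\partial_t\vw+\vu\cdot\Grad\vw)} .
\]
It remains to show that
\begin{equation} \label{I}
|I|\le\delta\cQ+C_\delta(\cD+\cT+\cH\cE).
\end{equation}
We shall use the pointwise bound
\begin{equation} \label{visc}
|\cL_i^*(\nu_iW_i)|\lesssim\nu_i\Big(|\Grad W_i|+\frac{|W_i||\Grad\sigma|}{\sigma}\Big),
\end{equation}
where $\cL_1^*=-\sqrt2\,\Div$ and $\cL_2^*=\Curl$.

\medskip\noindent{\bf Case \eqref{A}.}
Here $\nu_i\approx\sigma$ and $f\approx\sigma|W|^2$. By \eqref{k},
\begin{equation} \label{DA}
\begin{gathered}
\intO{\Big(\sigma|\Grad W|^2+\frac{|W|^2|\Grad\sigma|^2}{\sigma^3}+G^2\Big)}\lesssim\cD,\\
\intO{\Big(\frac{|W|^2|\vw|^2}{\sigma^2}+\frac{|\vw|^2|\Grad\sigma|^2}{\sigma^3}\Big)}\lesssim\cQ .
\end{gathered}
\end{equation}
As $\Curl(\vw/\sigma)$ is solenoidal, \eqref{sys} and \eqref{curlN} give
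\begin{align*}
I&=-\intO{\Curl\frac{\vw}{\sigma}\cdot\cL^*(\nu W)}+\intO{\Curl\frac{\vom}{\sigma}\cdot b\vg}\\
&\quad+\intO{\frac{\vB\cdot\Grad\sigma}{\sigma^2}\,\vom\cdot\vJ}+\intO{\frac R\sigma}.
\end{align*}
We have $|\Curl(\vw/\sigma)|\lesssim\sigma^{-1}\big(|\Grad W|+|\vw||\Grad\sigma|/\sigma\big)$. By \eqref{visc}, the first integrand is bounded by a multiple of
\[
|\Grad W|^2+\sigma^{1/2}|\Grad W|\,\frac{(|W|+|\vw|)|\Grad\sigma|}{\sigma^{3/2}}+\frac{|W||\vw|}{\sigma}\,G .
\]
In view of \eqref{DA}, the first integral is $\lesssim\cD+(\cD\cQ)^{1/2}$. The second is $\lesssim(\cD+\cQ)^{1/2}$, since $\|b\vg\|_2\lesssim1$. The third is bounded by
\[
\intO{|\vB|\,G^{1/2}\,\frac{|W||\vw|}{\sigma^{3/2}}}\lesssim\|\vB\|_4\,\cD^{1/4}\cQ^{1/2},
\]
and the fourth is $\lesssim\cT$. Since $\|\vB\|_4^4\lesssim\cH\cE$, Young's inequality gives \eqref{I}.

\medskip\noindent{\bf Case \eqref{B}.}
Here $f\gtrsim\sigma^{2/3}|W|^2$ and $k_i\gtrsim1$. Hence
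\begin{equation} \label{DB}
\|W/\sigma\|_4^4\lesssim\cQ, \qquad \sum_{i=1}^2\intO{\Big(\frac{|\cL_i^*(\nu_iW_i)|^2}{\nu_i}+\nu_i\Big|\Grad\frac{W_i}{\sigma}\Big|^2\Big)}\lesssim\cD .
\end{equation}
From \eqref{sys} we obtain
\begin{equation} \label{IB}
I=\intO{\PP\cL^*\frac W\sigma\cdot\big((b\vg,0)-\cL^*(\nu W)\big)}+\intO{\frac W\sigma\cdot\big(\cL\PP\vN+\vu\cdot\Grad W\big)} .
\end{equation}

The field $\cL_2^*(W_2/\sigma)$ is solenoidal, so the projection matters only for $\mathbf{y}=\cL_1^*(W_1/\sigma)$. Write $\PP\mathbf{y}=\mathbf{y}-\Grad\phi$, where $\Del\phi=\Div\mathbf{y}$ on $\TT$ and $\phi$ has zero mean. The Calder\'on--Zygmund inequality gives $\|\phi\|_4\lesssim\|W/\sigma\|_4\lesssim\cQ^{1/4}$. Testing the equation for $\phi$ by $\mu\phi$, we get
\[
\intO{\mu|\Grad\phi|^2}\lesssim\intO{\mu|\mathbf{y}|^2}+\intO{\frac{|\Grad\mu|^2}{\mu}\phi^2}\lesssim\cD+\|G\|_2\|\phi\|_4^2\lesssim\cD+(\cD\cQ)^{1/2}.
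\]
Here we used $|\Grad\mu|^2/\mu\lesssim G$, which follows from \eqref{nu}. By \eqref{DB} and the weighted Cauchy--Schwarz inequality, the first integral in \eqref{IB} is $\lesssim1+\cD+\cD^{3/4}\cQ^{1/4}$.

The Gagliardo--Nirenberg inequality $\|\Grad\vV\|_{8/3}^2\lesssim\|\vV\|_4\|\Grad^2\vV\|_2$ on $\TT$ yields
\[
\|\cL\PP\vN\|_{4/3}+\|\vu\cdot\Grad W\|_{4/3}\lesssim\|\vV\|_4\,\cD^{1/2}.
\]
Thus the second integral in \eqref{IB} is $\lesssim\cQ^{1/4}\|\vV\|_4\cD^{1/2}$. Again \eqref{I} follows from \eqref{basic} and Young's inequality.
\end{proof}

\subsection{Stretching terms}

\begin{Lemma} \label{L4}
For $t\in(0,T')$,
\[
\cT\lesssim(\cH\cE)^{1/3}(\cD+\cQ+\cH)^{2/3}.
\]
\end{Lemma}

\begin{proof}
The thermal part of $\cT$ is $\lesssim\|G\|_2\|\sigma W\|_2$. It therefore suffices to prove
\begin{align}
\intO{\big(|\Du||\vom|^2+|\Grad\vu||\Grad\vB|^2\big)}&\lesssim(\cH\cE)^{1/3}\cQ^{1/6}(\cD+\cH)^{1/2}, \label{t1}\\
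\|\sigma W\|_2^2&\lesssim(\cH\cE)^{2/3}(\cD+\cH)^{1/3}. \label{t2}
\end{align}

\noindent{\bf Case \eqref{A}.}
By H\"older's inequality and \eqref{DA},
\[
K:=\intO{|W|^2|\vw|^{2/3}}=\intO{\big(\sigma|W|^2\big)^{2/3}\Big(\frac{|W|^2|\vw|^2}{\sigma^2}\Big)^{1/3}}\lesssim\cH^{2/3}\cQ^{1/3}.
\]
By \eqref{korn}, we also have $\|\Grad\vB\|_{8/3}^{8/3}\lesssim\|\vJ\|_{8/3}^{8/3}\le K$. Moreover,
\[
|\Du||\vom|^2+|\Grad\vu||\Grad\vB|^2\lesssim\big(|W||\vw|^{1/3}+|\Grad\vB|^{4/3}\big)|\Grad\vV|^{5/3},
\]
and
\[
\intO{|\Grad\vV|^{10/3}}\le\|\Grad\vV\|_2^{4/3}\|\Grad\vV\|_6^2\lesssim\cE^{2/3}\cD .
\]
The Cauchy--Schwarz inequality gives \eqref{t1}. For \eqref{t2} we estimate
\[
\intO{\sigma^2|W|^2}\lesssim\intO{f^{2/3}\big(\sigma^4|W|^2\big)^{1/3}}\le\cH^{2/3}\|\sigma\|_6^{4/3}\|W\|_6^{2/3}\lesssim(\cH\cE)^{2/3}\cD^{1/3}.
\]

\noindent{\bf Case \eqref{B}.}
Since $k_i\gtrsim1$, we have $\|\sqrt{\nu_i}\,W_i\|_{W^{1,2}}^2\lesssim\cD+\cH$. Hence $\|f\|_3\lesssim\cD+\cH$.

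By \eqref{korn}, the left--hand side of \eqref{t1} is $\lesssim\|W\|_3^3$. The bound $f\gtrsim\sigma^{2/3}|W|^2$ gives
\[
|W|^3\lesssim\frac{f|W|}{\sigma^{1/2}}=f^{5/6}\Big(\frac{f|W|^2}{\sigma^3}\Big)^{1/6}|W|^{2/3}.
\]
Apply H\"older's inequality with the exponents $2$, $6$, $3$, and use $\intO{f^{5/3}}\le\|f\|_1^{2/3}\|f\|_3$. This proves \eqref{t1}. Finally,
\[
\intO{\sigma^2|W|^2}\lesssim\intO{\sigma^{4/3}f}\le\|\sigma\|_6^{4/3}\|f\|_{9/7}\le\|\sigma\|_6^{4/3}\|f\|_1^{2/3}\|f\|_3^{1/3},
\]
which yields \eqref{t2}.
\end{proof}

We can now close the first estimate. Consider
\[
\cF=1+\frac12\|\Grad\vU\|_2^2+\intB{\Phi}+\varepsilon\intO{\frac{|\vw|^2}{\sigma}}, \qquad\mbox{so that}\quad \cF\approx\cE .
\]
Add $\varepsilon$ times the inequality of Lemma \ref{L3} to \eqref{step1}. Fix $\varepsilon>0$ so small that the term $\varepsilon C\cD$ is absorbed. Then absorb $\cT$ by Lemma \ref{L4} and Young's inequality. The result is
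\begin{equation} \label{key}
\Dt\cF+c\,(\cD+\cQ)\le C\cH\cF .
\end{equation}
The coefficient $\cH$ is integrable in time by \eqref{en1}.

By \eqref{super}, inequality \eqref{key} implies $\Dt\cF+c\cF^2\le C\cH\cF$. In other words, $\Dt\cF^{-1}+C\cH\cF^{-1}\ge c$. Integration gives $\cF^{-1}(t)\gtrsim t$. Returning to \eqref{key}, we conclude
\begin{equation} \label{level1}
\cE(t)+\int_t^{T'}\cD\,{\rm d}s\lesssim\frac1t \qquad\mbox{for } 0<t<T' .
\end{equation}

\subsection{Time derivative}

Fix $\tau\in(0,T')$. From now on the constants may also depend on $\tau$. By \eqref{level1}, there is $t_0\in(\tau/2,\tau)$ with $\cD(t_0)\lesssim1$. Then $\vU(t_0)$ is bounded in $W^{2,2}(\Omega)$, and \eqref{diag} gives $\|\partial_t\vU(t_0)\|_2\lesssim1$.

By Proposition \ref{P1}, we may differentiate \eqref{sys} in time and take the scalar product with $\vU'=(\vV',\sigma')=\partial_t\vU$. Heat conduction has a favourable sign, since
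\[
-\intO{\partial_t(\Del\sigma+G)\,\sigma'}=\intO{\Big|\Grad\sigma'-\frac{\sigma'}{\sigma}\Grad\sigma\Big|^2}-\intB{\partial_\sigma\Gamma\,|\sigma'|^2}\ge0 .
\]
Lemma \ref{L1} with $\partial=\partial_t$, together with \eqref{korn}, thus gives
\[
\langle\partial_t\cA(\vU),\vU'\rangle\ge c\|\Grad\vV'\|_2^2 .
\]

In $\langle\partial_t\mathcal{N},\vU'\rangle$, the terms containing an undifferentiated $\vu$ or $\vB$ integrate to zero. The remaining terms are bounded by a multiple of
\[
\|\Grad\vV\|_2\|\vV'\|_4^2+\|\vV'\|_6\|\Grad\sigma\|_3\|\sigma'\|_2+\|\vU'\|_2^2 .
\]
We have $\|\vV'\|_4^2\lesssim\|\vV'\|_2^{1/2}\|\vV'\|_{W^{1,2}}^{3/2}$. Also $\cE\lesssim1$ and $\|\Grad\sigma\|_3^2\lesssim1+\cD$ on $[t_0,T')$. Young's inequality gives
\[
\Dt\|\vU'\|_2^2\lesssim(1+\cD)\|\vU'\|_2^2 .
\]
By \eqref{level1} and Gronwall's lemma,
\begin{equation} \label{level2}
\sup_{\tau\le t<T'}\|\partial_t\vU(t)\|_2\lesssim1 .
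\end{equation}

\subsection{Completing the proof of global regularity}

Let $t\in[\tau,T')$. The first identity in \eqref{en} and the bound \eqref{level2} give $\cH\lesssim1$. We now use Lemma \ref{L2} as an elliptic estimate at the fixed time $t$. By \eqref{sys},
\[
\cD\lesssim1+\big(\|\partial_t\vU\|_2+\|\mathcal{N}\|_2\big)\cD^{1/2}, \qquad \|\mathcal{N}\|_2\lesssim1+\|\vV\|_6\|\Grad\vU\|_3\lesssim1+\cD^{1/4}.
\]
Hence $\cD\lesssim1$. It follows that $y=(\vu,\vB,e)$ is bounded in $W^{2,2}(\Omega)$ and Lipschitz in time with values in $L^2(\Omega)$. By interpolation, $y$ is bounded in $C^{1/4}([\tau,T')\times\overline\Omega)$. The linear theory therefore applies to \eqref{diag} with uniform constants.

Let $r$ denote the right--hand side of \eqref{diag}. Since $\|\Grad y\|_6\lesssim1$, the Gagliardo--Nirenberg inequality gives
\[
\|r\|_6\lesssim1+\|\Grad y\|_{12}^2\lesssim1+\|\Grad y\|_6^{3/2}\|y\|_{W^{2,6}}^{1/2}\lesssim1+\|y\|_{W^{2,6}}^{1/2}.
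\]
Take a smooth function $\psi(t)$ with $0\le\psi\le1$, $\psi=0$ for $t\le\tau$, and $\psi=1$ for $t\ge2\tau$. The linear estimate for $\psi y$ reads
\[
\|\psi y\|_{X(\tau,t)}\lesssim1+\|\psi y\|_{X(\tau,t)}^{1/2} \qquad\mbox{for all } t\in(\tau,T').
\]
Hence $\|y\|_{X(2\tau,T')}\lesssim1$ whenever $2\tau<T'$.

Since $T$ is arbitrary, Proposition \ref{P1} gives $T_{\max}=\infty$. Since $\tau$ is arbitrary, we obtain \eqref{g2}. Finally, \eqref{g1} follows from \eqref{level1} and $|\Grad\sqrt e|\le|\Grad\sigma|$. This completes the proof of Theorem \ref{T1}. \qed

\section{Finite energy data}
\label{f}

The bounds \eqref{g1} and \eqref{g2} depend on the initial state only through its energy. We may therefore consider data in the class
\begin{equation} \label{f1}
\vu_0,\vB_0\in L^2(\Omega;\mathbb{R}^3), \qquad \Div\vu_0=\Div\vB_0=0, \qquad e_0\in L^1(\Omega),\quad e_0\ge\ue .
\end{equation}
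We also require $\vu_0\cdot\vn|_{\partial\Omega}=0$, and $\vB_0\cdot\vn|_{\partial\Omega}=0$ in the second case of \eqref{p6}.

\subsection{Approximation}

The reflection of $\vV_0=(\vu_0,\vB_0)$ is solenoidal on $\TT$. Mollifying it with a radial kernel gives smooth fields $\vV_{0,n}\to\vV_0$ in $L^2$ that satisfy \eqref{bc}. Choose smooth functions $e_{0,n}\ge\ue$ converging to $e_0$ in $L^1(\Omega)$. Near each wall, let them coincide with $e_B$, extended independently of $x_3$. These data are regular, and their energies are uniformly bounded.

Let $(\vV_n,e_n)$ be the corresponding solutions given by Theorem \ref{T1}. By \eqref{g2}, a subsequence converges to a limit $(\vV,e)$. For all $0<\tau<T$, the convergence is weak in $X(\tau,T)$ and strong in $C([\tau,T];C^1(\overline\Omega))$. The limit is thus a strong solution on each $[\tau,T]$. By Proposition \ref{P1}, it is classical for $t>0$.

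\subsection{Attainment of the initial data}

Let $0<t\le1$. By \eqref{nu} and \eqref{en1}, we have $\|\nu W_n\|_1\lesssim\cH_n^{1/2}$. Testing the equation for $\vV_n$ by a smooth solenoidal field $\boldsymbol\varphi$ on $\TT$ and letting $n\to\infty$, we get
\[
|\langle\vV(t)-\vV_0,\boldsymbol\varphi\rangle|\le C_{\boldsymbol\varphi}\sqrt t .
\]
Hence $\vV(t)\to\vV_0$ weakly in $L^2$ as $t\to0$. Next, \eqref{en} gives
\[
\frac12\|\vV(t)\|_2^2+\limsup_{n\to\infty}\int_0^t\intO{f_n}\,{\rm d}s\le\frac12\|\vV_0\|_2^2+Ct .
\]
By weak lower semicontinuity of the norm, $\vV(t)\to\vV_0$ strongly in $L^2$, and
\begin{equation} \label{f2}
\lim_{t\to0}\,\limsup_{n\to\infty}\int_0^t\intO{f_n}\,{\rm d}s=0 .
\end{equation}

Finally, \eqref{en1}, \eqref{basic}, and \eqref{level1} imply, for $0<s\le1$,
\[
\|e_n(s)\|_{W^{1,1}}\lesssim s^{-1/2}, \qquad \|e_n\vu_n(s)\|_1\lesssim\|\sigma_n\|_2\|\sigma_n\|_3\|\vu_n\|_6\lesssim s^{-1/4}\cH_n^{1/2}(s).
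\]
Testing \eqref{p4} by $\varphi\in C^1(\overline\Omega)$ therefore yields
\[
\Big|\intO{(e_n(t)-e_{0,n})\varphi}\Big|\le C_\varphi\Big(t^{1/4}+\int_0^t\intO{f_n}\,{\rm d}s\Big).
\]
In view of \eqref{f2} and the uniform $L^1$ bound on $e$, we obtain the following result.

\begin{mdframed}
\begin{Theorem}[{\bf Instantaneous regularization}] \label{T2}
Under the hypotheses of Theorem \ref{T1}, let the initial data belong to the finite energy class \eqref{f1}, with the normal trace conditions stated there.

Then problem \eqref{p1}--\eqref{p7} has a global solution that is classical for all $t>0$ and satisfies \eqref{g1} and \eqref{g2}. As $t\to0$,
\[
\vu(t)\to\vu_0,\ \ \vB(t)\to\vB_0\ \mbox{ in } L^2(\Omega), \qquad \intO{e(t)\varphi}\to\intO{e_0\varphi}\ \mbox{ for all } \varphi\in C(\overline\Omega).
\]
\end{Theorem}
\end{mdframed}

\begin{Remark}
For $t>0$, these solutions satisfy the balances of internal energy, total energy, and entropy as pointwise equalities. We do not claim uniqueness for data that are not regular.
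\end{Remark}

\section{Concluding remarks}
\label{C}

We list two immediate consequences of the proofs, followed by the questions that they leave open.

\begin{itemize}
\item Both theorems hold for $\Omega=\TT^3$. The proofs are the same, with all boundary integrals absent.

\item The problem is autonomous. By \eqref{g2}, a solution whose energy stays bounded has a trajectory $\{(\vu,\vB,e)(t)\mid t\ge1\}$ that is precompact in $C^1(\overline\Omega)$.

\item Global regularity for the \emph{compressible} system of \cite{FGKS} is not established here. Lemma \ref{L1} is purely algebraic and does not use incompressibility. With a variable density, however, the integration by parts in \eqref{m1} produces the gradient of the density, which we do not control.

\item Constant thermal diffusivity is what makes heat conduction monotone in $\sigma$. The bound $|\Gamma|\lesssim\sigma$ is used in Lemma \ref{L2}, so the Dirichlet condition for the temperature, formally $\lambda=\infty$, is not included.

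\item The exponent $\frac12$ is the limit of validity of Lemma \ref{L1}, and the exponent $\frac13$ is needed in \eqref{t2}. In particular, the combination $e\approx\vt^4$, $\mu\approx\vt$ allowed in \cite{FGKS} corresponds to the exponent $\frac14$ and lies outside our range. We do not know whether the range is sharp.
\end{itemize}

\end{document}
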